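\documentclass{article}

\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\C{{\mathbb C}}
\newcommand\F{{\mathbb F}}
\newcommand\Q{{\mathbb Q}}
\newcommand\Z{{\mathbb Z}}
\newcommand\T{{\mathbb T}}
\newcommand\Gm{{\mathbb G}_m}
\newcommand\gal{{\mathrm{Gal}}}
\newcommand\GL{{\mathrm{GL}}}
\newcommand\spl{{\mathrm{split}}}
\newcommand\vol{\operatorname{vol}}
\newcommand\tilE{{\widetilde E}}
\newcommand\tilJ{{\widetilde J}}

\title{The Split Cartan Case of Serre's Uniformity Problem\\ without Transcendence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We give a short proof of the theorem of Bilu and Parent that, for large primes~$p$, the rational points of $X_\spl(p)$ are cusps or CM points. As in their proof, Mazur's method shows that the non-cuspidal points are integral. The rest is elementary: the Siegel functions, the height bounds and the isogeny estimates from transcendence theory are all replaced by two congruences modulo~$p$. The proof works for every ${p>10^4}$.
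\medskip

\noindent
2020 Mathematics Subject Classification 11G18 (primary), 11G05, 11G15 (secondary).
\end{abstract}

\section{Introduction}

Let~$p$ be a prime number. The modular curve $Y_\spl(p)$ classifies elliptic curves~$E$ together with an unordered pair $\{A,B\}$ of distinct subgroups of order~$p$. It is defined over~$\Q$, and adding the cusps gives the projective curve $X_\spl(p)$. We write $Y_\spl(p)(\Z)$ for the set of rational points whose $j$-invariant lies in~$\Z$. Most of this note is devoted to an elementary proof of the following statement.

\begin{theorem}
\label{tint}
If ${p>10^4}$, then $Y_\spl(p)(\Z)$ consists of CM points.
\end{theorem}

The proof occupies Sections~\ref{slat}--\ref{sproof}. It needs only the $q$-expansions of~$\Delta$ and~$j$ and the basic theory of reduction of elliptic curves, as found in~\cite{Si}.

The interest of $X_\spl(p)$ comes from Galois representations. For a non-CM elliptic curve~$E$ over~$\Q$, Serre~\cite{Se72} showed that ${\gal(\bar\Q/\Q)\to\GL(E[p])}$ is onto once~$p$ is large, and he raised the question of a bound valid for all~$E$. One of the possibilities to be excluded is that the image normalizes a split Cartan subgroup, in which case~$E$ gives a rational point of $Y_\spl(p)$. By work of Mazur~\cite{Ma78}, Momose~\cite{Mo84} and Merel~\cite{Me07}, such points are integral for large~$p$. Theorem~\ref{tint} therefore yields the main result of Bilu and Parent~\cite{BP11}, with an explicit constant.

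\begin{theorem}
\label{tmain}
If ${p>10^4}$, then $X_\spl(p)$ has no rational points besides cusps and CM points. Equivalently, for such~$p$ no non-CM elliptic curve over~$\Q$ has its mod~$p$ Galois image inside the normalizer of a split Cartan subgroup.
\end{theorem}

Parent~\cite{Pa05} and Rebolledo~\cite{Re08} had obtained this conclusion for sets of primes of positive density. Bilu and Parent reached all large primes by comparing two bounds for a non-CM integral point. Runge's method, applied to a product of Siegel functions, gives ${\log|j|\ll p^{1/2}}$. The isogeny theorem of Masser and W\"ustholz~\cite{MW90}, in the sharper form of Pellarin~\cite{Pe01}, gives ${\log|j|\gg p}$. Using the isogeny bounds of Gaudron and R\'emond~\cite{GR14}, Bilu, Parent and Rebolledo~\cite{BPR13} made the same argument work for ${p>1.4\cdot10^7}$ (a numerically sharper version is in~\cite{GR14}), and they treated the other primes ${p\ge11}$, ${p\ne13}$, by computer. Level~$13$ was settled by quadratic Chabauty in~\cite{BDMTV}. As for Serre's question in general, Turcas~\cite{Tu26} derives a positive answer from the Bombieri--Lang conjecture, and he reports an announcement by Alp\"oge, so far without proofs, of an unconditional bound. All the proofs known to us that cover every large~$p$ in the split Cartan case go through an isogeny estimate.

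Our argument does not bound~$j$ at all. Let $j$, $j_A$, $j_B$ be the invariants of $E$, $E/A$, $E/B$ at an integral point. We show that there are rational integers~$r$ and~$s$ with
$$
r^3=j\,j_Aj_B,\qquad s^2=(j_A-1728)(j_B-1728),\qquad r\equiv j,\quad s\equiv j-1728\pmod p .
$$
Over~$\C$ we find that ${j_B=\overline{j_A}}$, and that ${r-j}$ and ${s-(j-1728)}$ are bounded by an absolute constant. For large~$p$ both differences must vanish. Then~$j_A$ lies at the same distances from~$0$ and from~$1728$ as the real number~$j$, so ${j_A=j}$ and~$E$ has complex multiplication.

Two ingredients come from earlier work. The description of the reduction at~$p$ (Lemma~\ref{lred}) is essentially in \cite{Mo84,Pa05} and in the appendix of~\cite{BP11}. The idea of evaluating a modular unit at the integral point is that of Bilu and Parent: our~$u$ is the value of a function whose $p$-th power has the same divisor as their unit, and they suggest themselves that this unit could be written in terms of~$\Delta$. What we add is the use of~$c_4$ and~$c_6$ alongside~$\Delta$, which produces~$r$ and~$s$.

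The only deep result left in the proof of Theorem~\ref{tmain} is Mazur's theorem on the Eisenstein quotient, on which integrality rests. We claim nothing new for that step, whose proof is recalled in the appendix.

\paragraph{Convention}
Points with ${j\in\{0,1728\}}$ are integral and CM, so we discard them. Any other point of $Y_\spl(p)(\Q)$ is represented by an elliptic curve~$E$ over~$\Q$ and a pair $\{A,B\}$ which is stable under $\gal(\bar\Q/\Q)$, because the automorphisms~$\pm1$ of~$E$ preserve all subgroups. Both~$A$ and~$B$ are then defined over a field~$K$ of degree at most~$2$. We write ${\alpha\colon E\to E_A=E/A}$ and ${\beta\colon E\to E_B=E/B}$ for the quotient maps, and~$\hat\alpha$ for the dual of~$\alpha$. We fix embeddings of~$\bar\Q$ into~$\C$ and into each~$\bar\Q_\ell$.

\section{Complex Lattices}
\label{slat}

Let ${\Lambda\subset\C}$ be a lattice, with covolume $\vol(\Lambda)$ and discriminant ${\Delta(\Lambda)=g_2^3-27g_3^2}$. Put
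$$
y(\Lambda)=\max_{0\ne\lambda\in\Lambda}\frac{\vol(\Lambda)}{|\lambda|^2},\qquad
\delta(\Lambda)=-\log\bigl((2\pi)^{-12}\vol(\Lambda)^6|\Delta(\Lambda)|\bigr).
$$
Both numbers are invariant under homothety and under complex conjugation. The lattice~$\Lambda$ is homothetic to ${\Z+\Z\tau}$ with ${\operatorname{Im}\tau=y=y(\Lambda)\ge\sqrt3/2}$, and ${q=e^{2\pi i\tau}}$ satisfies ${|q|<1/230}$. From ${\Delta(\Z+\Z\tau)=(2\pi)^{12}q\prod_{n\ge1}(1-q^n)^{24}}$ we get
\begin{equation}
\label{edelta}
|\delta(\Lambda)-\psi(y)|\le\frac{24|q|}{(1-|q|)^2}\le25e^{-2\pi y}<0.11,\qquad\text{where}\quad\psi(y)=2\pi y-6\log y .
\end{equation}
Since ${-0.15<\log y\le y/e}$, it follows that
\begin{equation}
\label{erough}
3y(\Lambda)\le\delta(\Lambda)\le8y(\Lambda).
\end{equation}

The main point of this section is that~$\delta$ determines~$|j|$ up to a bounded \emph{additive} error.

\begin{proposition}
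\label{pclose}
If ${\delta(\Lambda)=\delta(\Lambda')}$, then for ${c=0}$ and ${c=1728}$ we have
$$
\bigl|\,|j(\Lambda)-c|-|j(\Lambda')-c|\,\bigr|<10^4 .
$$
\end{proposition}

\begin{proof}
The $q$-expansion of~$j$ has positive coefficients, and ${j(i\sqrt3/2)<2310}$. Hence, as in \cite[Lemma~1]{BMZ13},
$$
|j(\tau)-q^{-1}-744|\le j(i\sqrt3/2)-e^{\pi\sqrt3}-744<1400 .
$$
Since ${|744-c|\le984}$, we obtain
\begin{equation}
\label{ej}
\bigl|\,|j(\Lambda)-c|-e^{2\pi y(\Lambda)}\bigr|<2500 .
\end{equation}
Write ${y=y(\Lambda)}$ and ${y'=y(\Lambda')}$, where we may assume ${y\le y'}$. It remains to show that ${e^{2\pi y'}-e^{2\pi y}\le5000}$. By~\eqref{edelta},
$$
\psi(y')-\psi(y)\le50e^{-2\pi y}<0.22 .
$$
The function~$\psi$ is convex, and its derivative exceeds $2\pi/5$ on $[1.2,\infty)$.

If ${y\ge1.2}$, then ${2\pi(y'-y)\le250e^{-2\pi y}<1}$. As ${e^x-1\le2x}$ on $[0,1]$, this gives ${e^{2\pi y'}-e^{2\pi y}\le500}$.

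If ${y<1.2}$, then ${\psi(y)\le\max\{\psi(\sqrt3/2),\psi(1.2)\}<6.45}$, so ${\psi(y')<6.67<\psi(1.35)}$. Hence ${y'<1.35}$ and ${e^{2\pi y'}<5000}$.
\end{proof}

The next lemma will tell us that~$K$ is imaginary.

\begin{lemma}
\label{lreal}
Let ${p\ge23}$, and let ${\Lambda_1\ne\Lambda_2}$ be lattices containing~$\Lambda$ with index~$p$. If each of the three lattices is stable under complex conjugation, then ${\delta(\Lambda_1)+\delta(\Lambda_2)>2\delta(\Lambda)}$.
\end{lemma}

\begin{proof}
Conjugation acts on ${p^{-1}\Lambda/\Lambda}$ with eigenvalues~$1$ and~$-1$, so $\Lambda_1/\Lambda$ and $\Lambda_2/\Lambda$ are its only stable lines. Let~$\lambda$ be a shortest non-zero vector of~$\Lambda$. One of ${\lambda\pm\bar\lambda}$ is non-zero, and it is a multiple of a primitive vector ${\mu\in\Lambda}$ with ${\bar\mu=\pm\mu}$ and ${|\mu|\le2|\lambda|}$. Then $\mu/p$ spans a stable line, say ${\mu/p\in\Lambda_1}$. Since ${\vol(\Lambda_1)=\vol(\Lambda)/p}$, we get ${y(\Lambda_1)\ge p\,y(\Lambda)/4}$. By~\eqref{erough} we have ${\delta(\Lambda_2)>0}$ and
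\[
\delta(\Lambda_1)\ge\tfrac34\,p\,y(\Lambda)>16y(\Lambda)\ge2\delta(\Lambda).\qedhere
\]
\end{proof}

\section{Three Integers}
\label{sthree}

Throughout this section ${p\ge29}$, and $(E,\{A,B\})$ is a rational point of $Y_\spl(p)$ as in the Convention.

An elliptic curve with a non-zero invariant differential~$\omega$ has the usual Weierstrass invariants ${F=c_4,c_6,\Delta}$, of weights ${k=4,6,12}$. They satisfy
$$
F(E,\lambda\omega)=\lambda^{-k}F(E,\omega),\qquad c_4^3=j\Delta,\qquad c_6^2=(j-1728)\Delta .
$$
We carry~$\omega$ along the chain
$$
E_A\xrightarrow{\ \hat\alpha\ }E\xrightarrow{\ \beta\ }E_B ,
$$
that is, we define~$\omega_A$ and~$\omega_B$ by ${\omega_A=\hat\alpha^*\omega}$ and ${\beta^*\omega_B=\omega}$. Writing~$F$ for $F(E,\omega)$, we put
$$
F^\sharp=F(E_A,\omega_A)\,F(E_B,\omega_B),\qquad
u=\frac{\Delta^\sharp}{\Delta^2},\qquad r=\frac{c_4c_4^\sharp}{\Delta},\qquad s=\frac{c_6^\sharp}{\Delta}.
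$$
The numbers $u$, $r$, $s$ have weight~$0$, so they do not depend on~$\omega$. Exchanging the roles of~$A$ and~$B$ replaces~$\omega_A$ by $\omega_A/p$ and~$\omega_B$ by $p\omega_B$, which leaves~$F^\sharp$ unchanged. Thus $u$, $r$, $s$ depend only on the unordered pair $\{A,B\}$, and so they are rational.

\begin{proposition}
\label{pcong}
Assume that ${j\in\Z}$. Then ${u=1}$, and~$r$ and~$s$ are integers satisfying
\begin{gather}
\label{epow}
r^3=j\,j_Aj_B,\qquad s^2=(j_A-1728)(j_B-1728),\\
\label{econg}
r\equiv j\pmod p,\qquad s\equiv j-1728\pmod p .
\end{gather}
\end{proposition}

To prove this we have to reduce the chain modulo~$p$. Suppose that~$j$ is $p$-integral. Over ${L=\Q_p(p^{1/12})}$ we can rescale a short Weierstrass equation of~$E$ so that~$\Delta$ is a unit, and then~$c_4$ and~$c_6$ are integral. So~$E$ has good reduction over~$L$. As $L/\Q_p$ is totally ramified, the reduced curve~$\tilE$ is defined over~$\F_p$. Let ${V\colon\tilE\to\tilE}$ be the dual of its Frobenius endomorphism.

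\begin{lemma}
\label{lred}
Assume that~$j$ is $p$-integral. Then~$\tilE$ is ordinary, so that~$V$ is separable. After exchanging~$A$ and~$B$ if necessary, the reductions of~$E_A$ and~$E_B$ can be identified with~$\tilE$ over~$\bar\F_p$ in such a way that both~$\hat\alpha$ and~$\beta$ reduce to~$V$.
\end{lemma}

\begin{proof}
Put ${M=LK}$, and normalize the valuation~$v$ of~$\bar\Q_p$ by ${v(M^\times)=\Z}$. Then ${v(p)\le24<p-1}$. Let~$C$ be the kernel of reduction on $E[p]$. Its order is~$p$ or~$p^2$.

Suppose that ${C=E[p]}$, and let~$z$ be the parameter of the formal group of~$E$. The non-zero points of~$A$ are multiples of one another, so $v(z)$ takes a single positive value on them. The product of their parameters lies in~$M$, so this value is at least $1/(p-1)$. The same bound holds on~$B$, and hence on ${E[p]=A+B}$. But the parameters of the ${p^2-1}$ non-zero points of $E[p]$ are distinct zeros of the integral power series ${[p](z)/z=p+\cdots}$, so their product divides~$p$. This gives ${v(p)\ge p+1}$, which is false. Thus~$C$ has order~$p$, and~$\tilE$ is ordinary.

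Suppose that~$C$ is neither~$A$ nor~$B$. Then the inertia group of~$M$ preserves three lines of $E[p]$, so it acts by scalars. It acts trivially on $E[p]/C$, hence on $E[p]$, hence on~$\mu_p$ by the Weil pairing. This gives ${v(p)\ge p-1}$, which is false again. We may therefore assume that ${C=A}$.

Now~$A$ reduces to~$0$, so the reduction of~$\alpha$ is inseparable of degree~$p$. It is thus the Frobenius of~$\tilE$ followed by an isomorphism, and taking duals gives the claim for~$\hat\alpha$. The group~$B$ reduces onto ${\tilE[p](\bar\F_p)=\ker V}$, so the reduction of~$\beta$ is~$V$ followed by an isomorphism.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pcong}]
Let~$\ell$ be any prime. Since ${j\in\Z}$, the curves $E$, $E_A$, $E_B$ have good reduction over a finite extension of~$\Q_\ell$. Choose for~$\omega$ a generator of the invariant differentials on the smooth model of~$E$. The reductions of~$\hat\alpha$ and~$\beta$ are separable: this is clear if ${\ell\ne p}$, and for ${\ell=p}$ it holds if we order~$A$ and~$B$ as in Lemma~\ref{lred}. Hence~$\omega_A$ and~$\omega_B$ are generators as well. So on all three curves~$c_4$ and~$c_6$ are integral at~$\ell$, and~$\Delta$ is a unit. As~$\ell$ is arbitrary, ${r,s\in\Z}$ and ${u=\pm1}$.

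Take ${\ell=p}$, and write ${V^*\tilde\omega=h\tilde\omega}$, where~$\tilde\omega$ is the reduction of~$\omega$ and ${h\ne0}$. By Lemma~\ref{lred}, the pairs $(E_A,\omega_A)$ and $(E_B,\omega_B)$ reduce to $(\tilE,h\tilde\omega)$ and $(\tilE,h^{-1}\tilde\omega)$. The factors~$h^{-k}$ and~$h^k$ cancel in~$F^\sharp$, so~$F^\sharp$ and~$F^2$ have the same reduction. Therefore
$$
u\equiv1,\qquad r\equiv c_4^3/\Delta=j,\qquad s\equiv c_6^2/\Delta=j-1728\pmod p .
$$
In particular ${u=1}$. Finally, the definitions give ${r^3=u\,j\,j_Aj_B}$ and ${s^2=u(j_A-1728)(j_B-1728)}$.
\end{proof}

\section{Proof of Theorem~\ref{tint}}
\label{sproof}

Let ${p>10^4}$, and let $(E,\{A,B\})$ be a point with ${j\in\Z\smallsetminus\{0,1728\}}$. Choose~$\omega$ defined over~$\Q$. Its period lattice~$\Lambda$ is stable under complex conjugation. Write ${A=\Lambda_A/\Lambda}$ and ${B=\Lambda_B/\Lambda}$.

The period lattices of~$\omega_A$ and~$\omega_B$ are $p\Lambda_A$ and~$\Lambda_B$, of covolumes $p\vol(\Lambda)$ and $\vol(\Lambda)/p$. The equality ${u=1}$ says that ${\Delta(p\Lambda_A)\Delta(\Lambda_B)=\Delta(\Lambda)^2}$, whence
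\begin{equation}
\label{emean}
\delta(\Lambda_A)+\delta(\Lambda_B)=2\delta(\Lambda).
\end{equation}
Complex conjugation permutes~$\Lambda_A$ and~$\Lambda_B$. By Lemma~\ref{lreal} it cannot fix them, so it exchanges them. Thus ${j_B=\overline{j_A}}$, and~\eqref{emean} becomes ${\delta(\Lambda_A)=\delta(\Lambda)}$. Proposition~\ref{pclose} now gives
\begin{equation}
\label{enear}
\bigl|\,|j_A|-|j|\,\bigr|<p,\qquad\bigl|\,|j_A-1728|-|j-1728|\,\bigr|<p .
\end{equation}

By~\eqref{epow} we have ${r^3=j|j_A|^2}$. So ${r/j\ge0}$, and~$|r|$ lies between~$|j|$ and~$|j_A|$. Hence ${|r-j|<p}$ by~\eqref{enear}, and~\eqref{econg} forces ${r=j}$. This means that
\begin{equation}
\label{ecirc0}
|j_A|=|j| .
\end{equation}

Again by~\eqref{epow}, ${|s|=|j_A-1728|}$. Moreover ${c_6^\sharp=c_6(p\Lambda_A)\,c_6(\overline{\Lambda_A})=p^{-6}|c_6(\Lambda_A)|^2}$, so that ${s/(j-1728)=c_6^\sharp/c_6^2\ge0}$. Hence ${|s-(j-1728)|<p}$ by~\eqref{enear}, and~\eqref{econg} forces ${s=j-1728}$. This means that
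\begin{equation}
\label{ecirc1}
|j_A-1728|=|j-1728| .
\end{equation}

Subtracting the squares of~\eqref{ecirc0} and~\eqref{ecirc1} gives ${\operatorname{Re}j_A=j}$, and then~\eqref{ecirc0} gives ${j_A=j}$. So $E/A$ is isomorphic to~$E$ over~$\C$, and~$E$ has an endomorphism of degree~$p$. Since~$p$ is not a square, $E$ has complex multiplication. \qed

\begin{remark}
\begin{enumerate}
\item
Relation~\eqref{emean} says that~$E$ and~$E_A$ have the same stable Faltings height. It is a special case of the isogeny formula \cite[Lemma~5]{Fa83}.

\item
Write ${E(\C)\cong\C/(\Z+\Z\tau)}$ with ${\operatorname{Im}\tau=y(\Lambda)}$. An endomorphism of degree~$p$ is multiplication by some ${m+n\tau}$ with ${n\ne0}$ and ${|m+n\tau|^2=p}$, so ${y(\Lambda)\le p^{1/2}}$. By~\eqref{ej}, ${|j|<e^{2\pi\sqrt p}+2500}$. For ${p>10^4}$ we thus also recover the bound for integral points in \cite[Theorem~1.1]{BP11}, without its term $6\log p$.
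\end{enumerate}
\end{remark}

\section{Proof of Theorem~\ref{tmain}}

We pass from rational to integral points by the following result of \cite{Ma78,Mo84,Me07}, stated in the range covered by our appendix.

\begin{theorem}[Mazur, Momose, Merel]
\label{tmmm}
If ${p\ge29}$, then ${Y_\spl(p)(\Q)=Y_\spl(p)(\Z)}$.
\end{theorem}

For ${p>10^4}$, a rational point of $X_\spl(p)$ which is not a cusp is integral by Theorem~\ref{tmmm}, and so it is a CM point by Theorem~\ref{tint}. The second formulation in Theorem~\ref{tmain} follows because the normalizer of a split Cartan subgroup is the stabilizer of an unordered pair of distinct lines in $E[p]$. \qed

\section{Appendix: Rational Points Are Integral}

For completeness we derive Theorem~\ref{tmmm} from Mazur's results on the Eisenstein quotient. The argument is that of Mazur and Momose, with Merel's treatment of the prime~$2$, and our presentation is close to the one in \cite[Section~6]{BP11}.

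Let~$J$ be the Jacobian of $X_0(p)$, let~$\T$ be its Hecke algebra, and let~$w$ be the Atkin--Lehner involution. The Eisenstein quotient is ${\tilJ=J/\gamma J}$, where ${\gamma\subset\T}$ is the intersection of the powers of the Eisenstein ideal. Let ${\phi\colon X_0(p)\to\tilJ}$ send~$x$ to the class of ${(x)-(\infty)}$.

\begin{theorem}[{Mazur \cite[Theorems~1 and~4, Proposition~II.17.10]{Ma77}}]
\label{tmaz}
The group $\tilJ(\Q)$ is cyclic, generated by $\phi(0)$, and its order is the numerator of ${(p-1)/12}$. The involution~$w$ acts on~$\tilJ$ as~$-1$.
\end{theorem}

For ${p\ge29}$ this order exceeds~$2$. We also use three standard facts.

\begin{enumerate}
\item[(a)]
On an abelian variety over~$\Q_\ell$, a $\Q_\ell$-rational torsion point which reduces to zero on the N\'eron model is zero if ${\ell>2}$, and has order at most~$2$ if ${\ell=2}$. (This follows from the formal logarithm.)

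\item[(b)]
The model of $X_0(p)$ over~$\Z$ is smooth away from the supersingular points in characteristic~$p$, and the Tate parameter is a formal coordinate along the section~$\infty$; see~\cite{DR73}. Morphisms from $X_0(p)$ to abelian varieties over~$\Q$ extend to morphisms from the smooth locus to the N\'eron models. For ${t\in\bar\Q_\ell}$ with ${0<|t|<1}$ we write ${x(t)=(\Gm/t^\Z,\mu_p)}$ for the point of coordinate~$t$. It reduces to~$\infty$.

\item[(c)]
The algebra ${\T\otimes\Q}$ is a product of fields, and ${(T,f)\mapsto a_1(Tf)}$ is a perfect pairing between~$\T$ and the group of cusp forms of weight~$2$ on $\Gamma_0(p)$ with coefficients in~$\Z$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{tmmm}]
Let $(E,\{A,B\})$ be a rational point. Since~$w$ exchanges the two cusps and acts on~$\tilJ$ as~$-1$, we have ${\phi(wx)=\phi(0)-\phi(x)}$. Hence the point
$$
g=\phi(E,B)-\phi\bigl(w(E,A)\bigr)=\phi(E,A)+\phi(E,B)-\phi(0)
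$$
is symmetric in~$A$ and~$B$. So it lies in the finite group $\tilJ(\Q)$.

Consider a prime~$\ell$ dividing the denominator of~$j$, if there is one. Up to a quadratic twist, which does not affect subgroups, $E$ is a Tate curve $\Gm/q^\Z$ over~$\Q_\ell$. Each subgroup of order~$p$ other than~$\mu_p$ is $\langle t\rangle$ for a unique $p$-th root~$t$ of~$q$, and ${w(E,\langle t\rangle)=x(t)}$. There are two cases.

\begin{enumerate}
\item[(i)]
${\{A,B\}=\{\mu_p,\langle t\rangle\}}$. The Galois group of~$\Q_\ell$ preserves~$\mu_p$, hence $\langle t\rangle$, so ${t\in\ell\Z_\ell}$. We have ${g=\phi(x(t^p))-\phi(x(t))}$.

\item[(ii)]
${\{A,B\}=\{\langle t\rangle,\langle t'\rangle\}}$. The primitive $p$-th root of unity $t/t'$ has degree at most~$2$ over~$\Q_\ell$, so ${\ell\ne p}$. We have ${g=\phi(0)-\phi(x(t))-\phi(x(t'))}$.
\end{enumerate}

We first show that ${g=0}$. If~$j$ is $p$-integral, then by Lemma~\ref{lred} the points $(E,B)$ and ${w(E,A)=(E_A,\ker\hat\alpha)}$ reduce to the same ordinary point $(\tilE,\ker V)$. If not, we are in case~(i) with ${\ell=p}$. Either way~$g$ reduces to zero modulo~$p$, and ${g=0}$ by~(a).

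In case~(ii) it follows that $\phi(0)$ reduces to zero modulo~$\ell$. As its order exceeds~$2$, this contradicts~(a).

In case~(i) it follows that ${\phi(x(t))=\phi(x(t^p))}$. Since ${\tilJ\ne0}$, the ideal ${\gamma\otimes\Q}$ is proper. By~(c), there is therefore a primitive element~$T$ of the lattice~$\T$ with ${T\gamma=0}$, and a cusp form~$f$ with integer coefficients such that ${Tf=\sum a_nq^n}$ has ${a_1=1}$. The endomorphism~$T$ of~$J$ factors through~$\tilJ$. So the morphism
$$
\theta\colon X_0(p)\to J,\qquad x\mapsto T\bigl((x)-(\infty)\bigr),
$$
takes the same value at $x(t)$ and $x(t^p)$. It pulls back the invariant differential~$\omega_f$ attached to~$f$ to ${\sum a_nq^{n-1}dq}$.

If ${\ell\ne p}$, then~$\omega_f$ is regular on the abelian scheme $J_{/\Z_\ell}$, by the $q$-expansion principle. Since ${a_1=1}$, some formal coordinate of~$J$ at the origin pulls back to a series ${S(q)\in q\Z_\ell[[q]]}$ whose linear coefficient is a unit. If ${\ell=p}$, we take instead ${S(q)=\sum a_nq^n/n}$, the pull-back of the formal integral of~$\omega_f$. In both cases the linear term of~$S$ dominates on $\ell\Z_\ell$ (in the second case because~$p$ is odd). Thus ${|S(t)|=|t|}$ and ${|S(t^p)|=|t|^p}$, whereas ${S(t)=S(t^p)}$. This contradiction shows that ${j\in\Z}$.
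\end{proof}

\end{document}
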